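# Erdős's pinned distance conjecture up to a polylogarithmic factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every set of $n$ points in the Euclidean plane contains a point that determines at least $cn/(\log n)^C$ distinct distances, where $c$ and $C$ are absolute constants. Moreover, in any finite planar set only $O(t(\log t)^C)$ points determine at most $t$ distances.

## 1. Introduction

For a finite set $P\subset\mathbb R^2$ and $a\in P$, let $\Delta_P(a)$ be the number of distinct nonzero distances from $a$ to points of $P$. Erdős's pinned distance conjecture asserts that every $n$-point set has a point with $\Delta_P(a)\gg n/\sqrt{\log n}$; see Lund and Petridis [7]. The square grid shows that this would be optimal [4].

Guth and Katz [5] proved that $P$ determines $\gg n/\log n$ distances in total, but their theorem does not provide a common endpoint. For pinned distances, Solymosi and Tóth [12] proved the bound $\gg n^{6/7}$. Tardos [14] and Katz and Tardos [6] improved the exponent, reaching $0.8641$.

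The best previous result is due to OpenAI [8]: for each fixed $\varepsilon>0$, all but $o(n)$ points determine at least $n^{1-\varepsilon}$ distances. That proof uses a limiting argument and gives no rate. We reduce the loss to a power of $\log n$.

**Theorem 1.** There are absolute constants $c,C>0$ such that every set $P$ of $n\ge2$ points in $\mathbb R^2$ contains a point $a$ with
$$\Delta_P(a)\ge \frac{cn}{(\log n)^C}.$$

**Corollary 2.** For every finite $P\subset\mathbb R^2$ and $t\ge2$, only $O(t(\log t)^C)$ points $a\in P$ have $\Delta_P(a)\le t$.

The corollary follows by applying Theorem 1 to the set of such points. It reduces the exceptional set in [8] from $o(n)$ to $O(n^{1-\varepsilon}(\log n)^C)$. It also shows that all but $O(n/\log n)$ points determine at least $n/(\log n)^{C+1}$ distances. We do not compute $C$, and the conjectured value $1/2$ remains open.

**Method.** The product formula supplies a weighted family of partitions in which all pairs of points share a cell equally often. Passing to a cell shrinks the set, which we regard as a gain. It also removes points from circles, which is a loss. We show that if all the points of an $m$-point set determine few distances, then the gain exceeds the loss by a factor of order $\log m$. A descent then gives the theorem.

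Suppose the gain is small. A determinant argument (§4) shows that all tuples of unusually small height lie on a hypersurface of low degree. Many isosceles triangles have unusually small height (§3). Since the set is not concentrated on a curve (§5), many of these triangles have their apex angle in one small set. Additive combinatorics (§6) then produces too many ratios of small height.

**Credit.** The use of the product formula and random grids in this problem is from [8]. Lemmas 5 and 6 are quantitative counterparts of steps in that paper, although we use none of its results. The main new ingredient is the lower bound for the gain. Proposition 7 is in the spirit of the determinant method [1], gcd bounds [3] and equidistribution of small points [15]. The calculus of dilates in §6 is familiar from sum-product theory [2].

The constants in $O(\cdot)$, $\ll$ and $\gg$ are absolute unless stated otherwise.

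## 2. Partitions and descent

Identify the plane with $\mathbb C$. By Tarski's transfer principle, any realizable pattern of equalities and non-equalities among distances is realized by points with algebraic coordinates. So we may assume that $P$ lies in a number field $\mathbb K\subset\mathbb C$ that is closed under complex conjugation. No constant will depend on $\mathbb K$.

### Heights

For each place $v$ of $\mathbb K$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value of $\mathbb Q$. **Every sum $\sum_v$ carries the weights $[\mathbb K_v:\mathbb Q_v]/[\mathbb K:\mathbb Q]$.** Put $\epsilon_v=1$ if $v$ is archimedean and $\epsilon_v=0$ otherwise. Then $\sum_v\epsilon_v=1$, and the product formula says that $\sum_v\log|\xi|_v=0$ for $\xi\ne0$.

The Weil height is $h(\xi)=\sum_v\log^+|\xi|_v$. For $\xi\neq0$ it equals $\frac12\sum_v\big|\log|\xi|_v\big|$. We use the standard facts
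$$h(\xi\xi')\le h(\xi)+h(\xi'),\quad h(\xi\pm\xi')\le h(\xi)+h(\xi')+\log2,\quad h(\xi^j)=|j|h(\xi),\quad h(\bar\xi)=h(\xi).$$
Also, a root of $T^2-sT+t$ has height at most $h(s)+h(t)+\log2$.

### Partitions

Let $B\subset\mathbb K$ have $m\ge2$ elements. For each place $v$ and each $\tau\in\mathbb R$ we partition $B$ into *cells*.

- If $v$ is non-archimedean, $a$ and $p$ share a cell when $\log|p-a|_v\le\tau$.
- If $v$ is archimedean, embed $B$ in $\mathbb C$ by an embedding that induces $v$. Partition it by a grid of squares of side $e^\tau$, with uniformly random direction and shift.

Let $\omega$ denote $(v,\tau)$ together with the grid, if there is one. The integral $\int d\omega$ means summing over $v$, integrating over $\tau$ and averaging over grids. Write $a\sim p$ if $a$ and $p$ share a cell, and write $B_\omega(a)$ for the cell of $a$.

Fix $v$ and $a\ne p$, and put $X=\log|p-a|_v$. At an archimedean place the grid separates the two points with probability at most $\sqrt2e^{X-\tau}$. Hence at every place
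$$a\sim p\ \Longrightarrow\ X\le\tau+\epsilon_v,\qquad \int_X^\infty\Pr_{\rm grid}(a\not\sim p)\,d\tau\le2\epsilon_v. \tag{1}$$
The probability that $a\sim p$ depends only on $\tau-X$ and $\epsilon_v$. Therefore
$$\int_{\mathbb R}\Big(\Pr_{\rm grid}(a\sim p)-1_{\tau\ge0}\Big)d\tau=c_*\epsilon_v-X$$
for an absolute constant $c_*$. By the product formula,
$$\int(1_{a\sim p}-1_{\tau\ge0})\,d\omega=c_*\qquad\text{for all }a\ne p. \tag{2}$$
This integral converges absolutely.

### Gain and loss

In expectations and probabilities, $(a,p)$ is a uniformly random ordered pair of distinct points of $B$. Put
$$\Gamma=\{q\in B:|q-a|=|p-a|\},\qquad k_B(a,p)=|\Gamma|.$$
Given $(a,\Gamma)$, the point $p$ is uniform on $\Gamma$. Also
$$\mathbb E\big[1/k_B(a,p)\mid a\big]=\Delta_B(a)/(m-1). \tag{3}$$
Define
$$\mathsf{Gain}=\int\mathbb E\Big[1_{a\sim p}\log\frac{m}{|B_\omega(a)|}\Big]d\omega,\qquad
\mathsf{Loss}=\int\mathbb E\Big[1_{a\sim p}\log\frac{k_B(a,p)}{k_{B_\omega(a)}(a,p)}\Big]d\omega .$$
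The integrands are bounded. They vanish if there is only one cell or if all cells are singletons, so both integrals are finite by (1). Both are unchanged by a similarity $z\mapsto\lambda z+\lambda'$ defined over $\mathbb K$, which only shifts $\tau$ at each place.

**Proposition 3.** There are absolute constants $0<\eta<1$ and $A>0$ such that, if
$$\Delta_B(a)\le\eta(m-1)\qquad\text{for every }a\in B, \tag{4}$$
then $(1+\log m)\,\mathsf{Loss}<A\,\mathsf{Gain}$.

*Proof of Theorem 1 from Proposition 3.* Put
$$\psi(m)=\log(1+\log m),\qquad Y=1+A\psi(n),\qquad K=e^{20Y/\eta},\qquad \phi(k)=\log^+(K/k).$$
Since $K=e^{20/\eta}(1+\log n)^{20A/\eta}$, it suffices to derive a contradiction from the assumption that $\Delta_P(a)\le(n-1)/K$ for all $a\in P$.

For $B\subset P$ with $|B|\ge2$, define
$$\bar\phi(B)=\mathbb E\,\phi(k_B(a,p)),\qquad \Psi(B)=\bar\phi(B)+A\psi(|B|).$$
By (3) and $\phi(k)\le K/k$, we have $\Psi(P)\le Y$. Choose $B$ minimizing $\Psi$, and put $m=|B|$ and $\bar\phi=\bar\phi(B)$. Then $\bar\phi\le Y<\log K$, so $m\ge3$.

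We first verify (4). Delete a point $z$ from $B$. Minimality gives $\bar\phi(B\setminus\{z\})\ge\bar\phi$. For each remaining centre, just one circle loses a point. If it had $k\ge2$ points, the sum of $\phi$ over its remaining points grows by at most $(k-1)\log\frac{k}{k-1}\le1$. Thus
$$(m-1)(m-2)\bar\phi\le m(m-1)\bar\phi-\sum_{p\ne z}\phi(k_B(z,p))+(m-1).$$
The mean of $\phi(k_B(z,p))$ over $p\neq z$ is therefore at most $2\bar\phi+1\le3Y$. By Markov's inequality, the proportion of $p$ with $k_B(z,p)\le\sqrt K$ is at most $6Y/\log K$. By (3),
$$\frac{\Delta_B(z)}{m-1}\le\frac{6Y}{\log K}+K^{-1/2}\le\eta .$$

Next, every cell $B'$ with at least two points has $\Psi(B')\ge\Psi(B)$. We also have
$$\phi(k_{B'})\le\phi(k_B)+\log\frac{k_B}{k_{B'}},\qquad \psi(m)-\psi(|B'|)\ge\frac{\log(m/|B'|)}{1+\log m}.$$
Summing over the cells with weights $|B'|(|B'|-1)$ gives, for every $\omega$,
$$0\le\mathbb E\Big[1_{a\sim p}\Big(\phi(k_B(a,p))-\bar\phi+\log\frac{k_B(a,p)}{k_{B_\omega(a)}(a,p)}-\frac{A\log(m/|B_\omega(a)|)}{1+\log m}\Big)\Big].$$
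Integrate over $\omega$. The term $\phi(k_B(a,p))-\bar\phi$ has mean zero, so in its contribution we may replace $1_{a\sim p}$ by $1_{a\sim p}-1_{\tau\ge0}$. By (2), that contribution is zero. Hence $A\,\mathsf{Gain}\le(1+\log m)\,\mathsf{Loss}$, contradicting Proposition 3. ∎

The rest of the paper proves Proposition 3. We assume (4) with $\eta$ sufficiently small. Note that (4) forces $m>1/\eta$, so $m$ is large. Implied constants do not depend on $\eta$.

## 3. The height of the configuration

Let $r=|p-a|^2=(p-a)(\bar p-\bar a)$, let $r'$ be an independent copy of $r$, and put
$$H=\mathbb E\,h(r/r').$$
We will show that $\mathsf{Loss}\ll H$ and $\mathsf{Gain}\gg H\log m$.

**Lemma 4.** We have $H\gg1$. After a similarity defined over $\mathbb K$, every $z\in B$ satisfies $h(z)\ll H$.

*Proof.* Let $\sigma:\mathbb K\to\mathbb C$ induce an archimedean place $v$. Take $5^8+1$ random distinct points of $B$, with squared distances $r_{ij}$. The matrix $(\sigma r_{ij})$ has rank at most $4$. Scale it so that its largest entry has modulus $1$. Its rows then lie in the sup-norm unit ball of a space of real dimension at most $8$.

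By a volume comparison, two rows $i\ne j$ are within distance $1/2$. Since the diagonal is zero, the $(i,j)$ entry has modulus at most $1/2$. So, for an independent $r'$,
$$\sum_{i<j}\big|\log|r_{ij}/r'|_v\big|\ge\log2.$$
Taking expectations and summing over archimedean $v$ gives $H\gg1$.

Now let $a,p,z$ be random distinct points, and put $u=(z-a)/(p-a)$. Then
$$u\bar u=\frac{|z-a|^2}{|p-a|^2},\qquad u+\bar u=1+u\bar u-\frac{|z-p|^2}{|p-a|^2}.$$
Each displayed ratio has expected height at most $2H$, by comparison with an independent $r'$. Hence $\mathbb E\,h(u)\ll H$. Fix a suitable pair $a,p$ and move it to $0,1$. Then at least $m/2$ points of $B$ have height $O(H)$.

By (4), every $z\in B$ is the centre of a circle through three of these points, say $p_1,p_2,p_3$. They are not collinear, so $(z,\bar z)$ is the unique solution of the linear system
$$z(\bar p_1-\bar p_j)+\bar z(p_1-p_j)=p_1\bar p_1-p_j\bar p_j\qquad(j=2,3).$$
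Cramer's rule gives $h(z)\ll H$. ∎

We keep this normalization. All differences of points of $B$, and all ratios of differences, now have height $O(H)$. Put
$$\alpha=\alpha(\omega,a)=\frac{|B_\omega(a)|-1}{m-1}=\mathbb E[1_{a\sim p}\mid a].$$
By (1),
$$\int_{\tau<0}\mathbb E\,\alpha\,d\omega+\int_{\tau\ge0}\mathbb E(1-\alpha)\,d\omega\le2\,\mathbb E\,h(p-a)+3\ll H. \tag{5}$$

**Lemma 5.** $\mathsf{Loss}\ll H$.

*Proof.* Let $f=|\Gamma\cap B_\omega(a)|/|\Gamma|$. Then
$$\mathsf{Loss}=\int\mathbb E[f\log(1/f)]\,d\omega,\qquad f\log(1/f)\le\min(1-f,\sqrt f).$$
The range $\tau\ge0$ contributes $O(H)$ by (5). Put
$$e_v(z)=\log^+|z|_v+\log^+|\bar z|_v,\qquad T_v=2\big(\big|\log|r|_v\big|+e_v(a)+2\epsilon_v\big).$$
The range $-T_v\le\tau<0$ contributes at most $\sum_v\mathbb E\,T_v\ll H$.

Suppose that $\tau<-T_v$ and $q\in\Gamma\cap B_\omega(a)$. Since $(q-a)(\bar q-\bar a)=r$, (1) gives
$$e_v(q)+e_v(a)+\epsilon_v\ge\log|\bar q-\bar a|_v\ge\log|r|_v+|\tau|-\epsilon_v.$$
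So $q$ belongs to the set $Q=\{z\in B:e_v(z)\ge|\tau|/2\}$, which depends only on $(v,\tau)$.

Let $\alpha'=|(B_\omega(a)\cap Q)\setminus\{a\}|/(m-1)$. By Jensen's inequality, with the convention $0/0=0$,
$$\mathbb E\big[\sqrt f\,1_{\tau<-T_v}\mid a\big]\le\sqrt{\alpha'}\le\alpha+\alpha'/\alpha .$$
The sum of $\alpha'/\alpha$ over the points $a$ of a cell $B'$ with $|B'|\ge2$ is exactly $|B'\cap Q|$. Hence $\mathbb E[\alpha'/\alpha]\le|Q|/m$. The remaining range therefore contributes at most
$$\int_{\tau<0}\Big(\mathbb E\,\alpha+\frac{|Q|}{m}\Big)d\omega\ll H+\sum_v\mathbb E\,e_v(p)\ll H.\qquad∎$$

For tuples with $x_1\ne x_2$, define
$$u_3(x_1,x_2,x_3)=\frac{x_3-x_1}{x_2-x_1},\qquad u_4(x_1,x_2,x_3,x_4)=\frac{x_4-x_3}{x_2-x_1}.$$
For $s=3,4$, let $h_s$ be the mean of $h(u_s(x))$ over $s$-tuples of distinct points of $B$. Then $h_s\ll H$. Two independent pairs are disjoint with probability $1-O(1/m)$, and the ratio of their squared lengths is $u_4\bar u_4$. So $H\le2h_4+O(H/m)$, and
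$$h_4\ge H/3. \tag{6}$$

Given $(a,p)$, choose $q$ uniformly from $\Gamma$ and put
$$u=\frac{q-a}{p-a}.$$
Then $|u|=1$, and each of $a,p,q$ is uniform on $B$. By (3) and (4), $\Pr(q=p)\le\eta$. The next lemma says that this random isosceles triangle often has smaller height than an average triangle.

**Lemma 6.** There is an absolute constant $0<\beta\le1/6$ such that
$$\Pr\big(h(u)\le h_3-\beta H\big)\ge10\beta .$$

*Proof.* At a place $v$, let $F_a$ be the distribution function of $\log|p-a|_v$ given $a$, and let $F_\Gamma$ be its distribution function given $(a,\Gamma)$. Then $\mathbb E[F_\Gamma\mid a]=F_a$.

Independent variables $X,X'$ with distribution function $F$ satisfy $\mathbb E(X-X')^+=\int F(1-F)$. Hence
$$\mathbb E\,h(u)=\sum_v\mathbb E\int F_\Gamma(1-F_\Gamma),\qquad \bar h:=\sum_v\mathbb E\int F_a(1-F_a)=\frac{m-2}{m-1}\,h_3 .$$
Consequently
$$V:=\bar h-\mathbb E\,h(u)=\sum_v\mathbb E\int(F_\Gamma-F_a)^2.$$
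Define $F_a^*$ and $F_\Gamma^*$ in the same way from $\log|\bar p-\bar a|_v$. They give the same $\bar h$ and $V$, because conjugation preserves heights. We claim that $V\gg H$.

Let $\mu(F)=2\int_{1/4}^{3/4}F^{-1}(y)\,dy$ be the interquartile mean, and let $\chi(y)$ be the point of $[1/4,3/4]$ nearest to $y$. Computing the area between two graphs in two ways gives
$$|\mu(F)-\mu(F')|\le2\int|\chi(F)-\chi(F')|.$$
For $y,y'\in[0,1]$ and $0<\lambda\le1$ we have
$$|\chi(y)-\chi(y')|\le\lambda y(1-y)+64(y-y')^2/\lambda .$$
Indeed, for $y\in[1/8,7/8]$ this follows from the AM–GM inequality. For other $y$, either the left side is zero or $|y-y'|\ge1/8$.

On $\Gamma$ the sum $\log|p-a|_v+\log|\bar p-\bar a|_v$ is the constant $\log|r|_v$. So $\mu(F_\Gamma)+\mu(F_\Gamma^*)=\log|r|_v$. With $b_v(a)=\mu(F_a)+\mu(F_a^*)$, we obtain
$$\mathcal D:=\sum_v\mathbb E\,\big|\log|r|_v-b_v(a)\big|\le4\lambda\bar h+256V/\lambda .$$

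Since $r$ is symmetric in $a$ and $p$, we have $\sum_v\mathbb E|b_v(a)-b_v(a')|\le2\mathcal D$ for independent uniform $a,a'$. Thus
$$2H=\sum_v\mathbb E\,\big|\log|r|_v-\log|r'|_v\big|\le4\mathcal D.$$
As $\bar h\ll H$, taking $\lambda$ to be a small constant gives $V\gg H$.

We have shown that $\mathbb E\,h(u)\le h_3-c_0H$ for an absolute $c_0>0$. Since $h(u)\ge0$ and $h_3\ll H$, Markov's inequality gives $\Pr(h(u)\le h_3-c_0H/2)\gg1$. ∎

## 4. Tuples of small height lie on a hypersurface

**Proposition 7.** For each $0<\delta<1$ there are $\theta>0$ and $N_0$, depending only on $\delta$, with the following property. Let $N$ be an integer with $N_0\le N\le\sqrt m$, and suppose that
$$\mathsf{Gain}\le\theta H\log N.$$
Then for each $s\in\{3,4\}$ there are a set $G_s\subset B$ with $|G_s|\ge(1-\delta)m$ and a nonzero polynomial $\Phi_s$ of degree at most $5N$ that vanishes on
$$\mathcal S=\{x\in(G_s)^s:\ x_1\ne x_2,\ h(u_s(x))\le h_s-\delta H\}.$$

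*Proof.* **Step 1: choosing nodes.** Choose disjoint $N$-element sets $Z_1,\dots,Z_s\subset B$ uniformly at random. Let $Z$ be their union and let $\mathcal Z=Z_1\times\dots\times Z_s$. For $a\in B\setminus Z$ put
$$\Lambda(a)=\sum_v\log^+\max_{z\in Z}|a-z|_v^{-1}.$$
Applying (1) at each place to the nearest $z$ gives
$$\Lambda(a)\le2+\int_{\tau<0}1\{B_\omega(a)\cap Z\ne\emptyset\}\,d\omega.$$
By the union bound, the expectation of $m^{-1}\sum_{a\in B\setminus Z}\Lambda(a)$ is at most
$$2+\int_{\tau<0}\mathbb E\min(1,sN\alpha)\,d\omega.$$
Distinguishing whether or not $|B_\omega(a)|\le m/\sqrt N$, we find
$$\min(1,sN\alpha)\le\frac{2sN}{\log N}\,\alpha\log\frac m{|B_\omega(a)|}+2\sqrt N\,\alpha .$$
By the hypothesis and (5), that expectation is therefore $O((\theta N+\sqrt N)H)$.

Let $h_{\mathcal Z}$ be the mean of $h(u_s(z))$ over $z\in\mathcal Z$. It has expectation $h_s$ and is always $O(H)$. So with probability $\gg\delta$,
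$$h_{\mathcal Z}\ge h_s-\delta H/4. \tag{7}$$
By Markov's inequality, applied twice, we can fix nodes satisfying (7) and a set $G_s\subset B\setminus Z$ with $|G_s|\ge m-sN-\delta m/2\ge(1-\delta)m$ such that
$$\Lambda(a)\ll\delta^{-2}(\theta N+\sqrt N)H\qquad(a\in G_s). \tag{8}$$
Suppose, for a contradiction, that no nonzero polynomial of degree at most $5N$ vanishes on $\mathcal S$.

**Step 2: a determinant.** Let $1\le J\le N$, and let $\zeta=(\zeta_1,\dots,\zeta_J)$ be indeterminates. Define linear forms in $x$ by
$$\ell_i(x)=(x_2-x_1)(u_s(x)-\zeta_i)=\sum_{j=1}^sc_{ij}x_j .$$
Each $c_{ij}$ is a nonzero element of $\mathbb Z[\zeta_i]$. For $z\in\mathcal Z$, $1\le i\le J$ and $1\le j\le s$, put
$$f_z(x)=\prod_{k=1}^s\frac1{x_k-z_k},\qquad g_{i,j,z}(x)=\frac1{\ell_i(x)}\prod_{k\ne j}\frac1{x_k-z_k}.$$
The function $g_{i,j,z}$ does not depend on $z_j$, and we list it only once. This gives $R=N^s+sJN^{s-1}$ functions.

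They are linearly independent over $\mathbb K(\zeta)$. To see this, multiply a linear relation by $\ell_i$ and restrict it to the hyperplane $\ell_i=0$. Only the terms $g_{i,\cdot,\cdot}$ remain. Now multiply by $\prod_{k\ne j}(x_k-z_k)$, and evaluate at the point of the hyperplane with $x_k=z_k$ for all $k\ne j$. At this point $x_j\notin Z_j$, because $\ell_i$ has no zero on $\mathcal Z$. So only the coefficient of $g_{i,j,z}$ survives, and it must be zero. The $f_z$ are independent by uniqueness of partial fractions.

Clearing denominators turns a nontrivial combination of the $R$ functions into a nonzero polynomial in $x$ and $\zeta$, of degree at most $sN+J\le5N$ in $x$. This polynomial cannot vanish on $\mathcal S$, since its coefficients as a polynomial in $\zeta$ would then vanish there too. Hence there are $x^{(1)},\dots,x^{(R)}\in\mathcal S$ at which the evaluation matrix of the $R$ functions has determinant $W(\zeta)\ne0$.

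Multiply the row of $x^{(\nu)}$ by $\prod_i(u_s(x^{(\nu)})-\zeta_i)$. All entries become polynomials in $\zeta$, and the determinant becomes
$$W^*=W\prod_{\nu=1}^R\prod_{i=1}^J\big(u_s(x^{(\nu)})-\zeta_i\big)\in\mathbb K[\zeta].$$
From $\ell_i(x)=\ell_i(z)+\sum_jc_{ij}(x_j-z_j)$ we get
$$f_z(x)-\sum_jc_{ij}\,g_{i,j,z}(x)=\ell_i(z)\,\frac{f_z(x)}{\ell_i(x)}.$$
For a fixed $i$, perform these column operations for all $z\in\mathcal Z$. In the rescaled matrix, the column of $f_z$ becomes divisible by $u_s(z)-\zeta_i$. So $\prod_z(u_s(z)-\zeta_i)$ divides $W^*$. These products are coprime for different $i$, and hence
$$\prod_{i=1}^J\prod_{z\in\mathcal Z}(u_s(z)-\zeta_i)\quad\text{divides}\quad W^*. \tag{9}$$

**Step 3: comparing heights.** For nonzero $E\in\mathbb K[\zeta]$, let $M_v(E)$ be the largest $v$-adic absolute value of a coefficient if $v$ is non-archimedean. If $v$ is archimedean, let $M_v(E)$ be the Mahler measure, that is, the geometric mean of $|E|$ on the unit torus in the corresponding embedding.

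Each $M_v$ is multiplicative and extends to rational functions. Moreover $M_v(E)$ is at least the absolute value of the lexicographically leading coefficient; in the archimedean case this follows from Jensen's formula. By the product formula, $\sum_v\log M_v(E)\ge0$ for every nonzero polynomial $E$. Finally, $\sum_v\log M_v(\xi-\zeta_i)=h(\xi)$. Thus (9) and the definition of $\mathcal S$ give
$$JN^sh_{\mathcal Z}\le\sum_v\log M_v(W^*)\le JR(h_s-\delta H)+\sum_v\log M_v(W). \tag{10}$$

We bound the last term by expanding the original determinant. For a row $x$, put
$$\lambda_v(x)=\max(1,|x_2-x_1|_v^{-1})\prod_{k=1}^s\max\Big(1,\max_{z\in Z}|x_k-z|_v^{-1}\Big).$$
At a non-archimedean place, $M_v$ is ultrametric, and every entry of the row has $M_v\le\lambda_v(x)$.

At an archimedean place, with $\zeta$ on the unit torus, every entry has modulus at most
$$\lambda_v(x)\max\Big(1,\max_i|u_s(x)-\zeta_i|_v^{-1}\Big).$$
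The last factor exceeds $e^t$ on a proportion $O(Je^{-t})$ of the torus, so its logarithm has mean $O(\log N)$. The $R!$ terms of the expansion contribute a further $\log R!=O(R\log N)$.

Since $\sum_v\log\lambda_v(x)=h(x_2-x_1)+\sum_k\Lambda(x_k)$, (8) and $H\gg1$ give
$$\sum_v\log M_v(W)\le O\big(R\,\delta^{-2}(\theta N+\sqrt N)H\big).$$
Divide (10) by $JR$:
$$\frac{h_{\mathcal Z}}{1+sJ/N}\le h_s-\delta H+O\Big(\frac{(\theta N+\sqrt N)H}{\delta^2J}\Big).$$
Take $J=\lfloor c_1\delta N\rfloor$ with $c_1$ a small absolute constant. By (7), the left side is at least $h_s-\delta H/2$. This is a contradiction when $\theta$ is small and $N_0$ is large in terms of $\delta$. ∎

## 5. Point sets on curves

We use two results of Raz, Sharir and de Zeeuw. The polynomial dependence on the degree in the first is essential.

**Theorem A** ([10, Theorem 1.1]). Let $F\in\mathbb C[x,y,z]$ be irreducible of degree $d$ and involve all three variables. Then one of the following holds.

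(i) $F$ has $O(d^{13/2}n^{11/6})$ zeros on every product of three $n$-element sets.

(ii) Near each point of $\{F=0\}$ outside a curve, the surface has an equation $\varphi_1(x)+\varphi_2(y)+\varphi_3(z)=0$ with injective analytic functions $\varphi_i$.

As noted in [10], in case (ii) there is for every $M$ a product of three $M$-element sets containing at least $M^2/4$ zeros of $F$.

**Theorem B** ([10, Theorem 6.1]). Let $\gamma_1,\gamma_2,\gamma_3\subset\mathbb C^2$ be irreducible curves of degree at most $d$, not necessarily distinct, whose union is neither a line nor a cubic. If $S_i\subset\gamma_i$ and $|S_i|\le n$, then $S_1\times S_2\times S_3$ contains $O_d(n^{11/6})$ collinear triples of distinct points.

**Lemma 8.** If no $\gamma_i$ is a line, then the bound in Theorem B is at most $d^{O(1)}n^{11/6}$.

*Proof.* Choose a linear coordinate on $\mathbb C^2$ that is injective on each $S_i$ and restricts to a finite map on each $\gamma_i$. The collinear triples form a surface of degree at most $2d^3$ in $\gamma_1\times\gamma_2\times\gamma_3$. Let $\Sigma$ be a component that contains a triple of distinct points. Its image under the three coordinates is an irreducible surface $\{F=0\}$ of degree at most $2d^3$.

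The polynomial $F$ involves every variable. Otherwise some $\gamma_i$ would lie on the line through two distinct points.

Suppose that (ii) holds for $F$. Taking preimages, we get sets of at most $dM$ points on the three curves whose product contains at least $M^2/4$ points of $\Sigma$. Only $O_\Sigma(M)$ of these triples have a repeated point, since such triples lie on a curve in $\Sigma$. This contradicts Theorem B as $M\to\infty$. So (i) holds, and we sum over the components $\Sigma$. ∎

**Lemma 9.** There is an absolute constant $C_1$ with the following property. If a set $S$ of $n\ge(2d)^{C_1}$ points of $\mathbb R^2$ lies on an algebraic curve of degree at most $d$, then $\max_a\Delta_S(a)\gg n$.

*Proof.* Decompose the curve into irreducible complex components. Discard the points that lie on more than one component, and then the components with at most one remaining point. This removes $O(d^2)$ points. There remains a set $S'$ of at least $n/4$ points whose components are either all lines or all non-lines.

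In each case we will specify $\gg n^2$ *admissible* pairs $(a,p)$ of distinct points of $S'$. We will show that there are $O(n^2)$ triples $(a,p,q)\in(S')^3$ with $(a,p)$ admissible and $|a-p|=|a-q|$. Cauchy–Schwarz then gives $\sum_a\Delta_S(a)\gg n^2$. In counting the triples we may assume that $p\ne q$.

**Case 1: no component is a line.** All pairs are admissible. The point $a$ lies on the perpendicular bisector $\ell$ of $p$ and $q$, and $|\ell\cap S'|\le d$. Let $\sigma_\ell$ be the reflection in $\ell$, and let $\gamma,\gamma'$ be the components containing $p,q$. There are four types of triples.

- *$|\ell\cap S'|\le3$.* There are at most $3n^2$ such triples.

- *$|\ell\cap S'|\ge4$ and $\sigma_\ell\gamma\ne\gamma'$.* Four collinear points cannot all lie on one irreducible cubic. So Lemma 8 shows that there are at most $d^{O(1)}n^{11/6}$ such lines. For each of them, Bézout's theorem leaves at most $d^2$ choices of $q$. This gives at most $d^{O(1)}n^{11/6}$ triples.

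- *$\sigma_\ell\gamma=\gamma'=\gamma$ is a circle.* Then $\ell$ passes through its centre. Either $a$ is that centre, and so is determined by $p$, or $(a,p)$ determines $\ell$ and hence $q$. This gives at most $2n^2$ triples.

- *All other triples with $\sigma_\ell\gamma=\gamma'$.* At most one reflection exchanges two distinct circles. If $\gamma$ is not a circle, it has at most $2d$ orientation-preserving symmetries (compare [9]). Indeed, their group contains no nontrivial translation, so it is abelian and consists of rotations about one point. The orbit of any other real point of $\gamma$ lies on a circle, and Bézout's theorem applies. Thus there are $O(d^3)$ possible lines $\ell$, and $O(d^4n)$ triples.

The total is $O(n^2)$ when $C_1$ is large.

**Case 2: all components are lines.** Call $(a,p)$ admissible if the lines of $a$ and $p$ are not perpendicular. Let $n_\vartheta$ be the number of points on lines of direction $\vartheta$. Since $\sum n_\vartheta n_{\vartheta+\pi/2}\le\sum n_\vartheta^2$, at most $|S'|^2/2$ pairs have perpendicular lines. So there are $\gg n^2$ admissible pairs.

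Fix the lines $L_0,L_1,L_2$ of $a,p,q$, and parametrize them by arclength parameters $s,t,w$. Take the origins of $L_1$ and $L_2$ to be the orthogonal projections of the origin of $L_0$. Let $\lambda\ne0$ and $\lambda'$ be the cosines of their angles with $L_0$, and let $D_i(s)$ be the squared distance from $a$ to $L_i$. The equation $|a-p|=|a-q|$ becomes $F=0$, where
$$F=(t-\lambda s)^2-(w-\lambda's)^2+D_1(s)-D_2(s)=t^2-w^2+e-s(2\lambda t-2\lambda'w+b)$$
for some constants $b,e$.

If $D_1\equiv D_2$, then $L_2$ is $L_1$ or its mirror image in $L_0$. Each $(a,p)$ has at most four such $q$ in total.

Otherwise, after a linear change of variables, $F$ has the form $XY+D(s)$ with $D\not\equiv0$. So $F$ is an irreducible quadric, and it involves all three variables. The surface $F=0$ is generically the graph of a rational function $s(t,w)$, for which
$$-\frac{\partial s/\partial t}{\partial s/\partial w}=\frac{t-\lambda s}{w-\lambda's}
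=\frac{\lambda t^2-2\lambda'tw+\lambda w^2+bt-\lambda e}{-\lambda't^2+2\lambda tw-\lambda'w^2+bw-\lambda'e}.$$
Suppose that (ii) of Theorem A holds. Then this rational function is locally a function of $t$ times a function of $w$. It is therefore a product of two univariate rational functions.

Since $\lambda\ne0$, the numerator has no nonconstant factor in only one variable. So it divides the denominator, and the ratio is constant. But then the irreducible quadric lies in a plane, which is impossible.

Hence (i) holds. The total number of triples is $O(n^2+d^3n^{11/6})=O(n^2)$. ∎

Lemma 9 and (4) show that every curve $\gamma$ of degree at most $d$ satisfies
$$|B\cap\gamma|\le(2d)^{C_1}+O(\eta m). \tag{11}$$

## 6. From few rotations to many dilations

For a finite set $X\subset\mathbb C$, let $\mathsf E(X)$ be the number of solutions of $x_1-x_2=x_3-x_4$ in $X$. We use the following standard facts about nonempty finite sets; see [13] and [11].

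- **Balog–Szemerédi–Gowers theorem.** If $\mathsf E(X)\ge|X|^3/L$ with $L\ge2$, then some $X'\subset X$ has $|X'|\ge L^{-O(1)}|X|$ and $|X'-X'|\le L^{O(1)}|X'|$.
- **Ruzsa's triangle inequality.** $|X-Y||Z|\le|X-Z||Z-Y|$. Thus $\mathrm d(X,Y)=\log\big(|X-Y|/\sqrt{|X||Y|}\big)$ satisfies the triangle inequality. It is symmetric, and is unchanged if both sets are dilated by the same nonzero factor.
- **Plünnecke–Ruzsa inequality.** If $|X+Y_i|\le L_i|X|$ for each $i$, then $|Y_1+\dots+Y_k|\le L_1\cdots L_k|X|$.

Recall the random ratio $u=(q-a)/(p-a)$ and the absolute constant $\beta$ of Lemma 6.

**Lemma 10.** Let $N\ge2$ and $G\subset B$. Let $U\subset\mathbb K\setminus\{1\}$ consist of at most $5N$ numbers of modulus $1$. Suppose that
$$\Pr(a,p\in G,\ u\in U)\ge\beta .$$
Then there are sets $S\subset G$ and $\Xi\subset\mathbb K$ such that
$$|S|\ge N^{-O(1)}m,\qquad|\Xi|>5N,\qquad|S-\xi S|\le N^{O(1)}|S|\quad\text{for all }\xi\in\Xi .$$

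*Proof.* **Step 1: choosing a scale.** Given $(a,p)$, take two independent copies $u',u''$ of $u$. They coincide with probability at most $\eta\le\beta^2/2$. By Cauchy–Schwarz, with probability at least $\beta^2/2$ we have $a,p\in G$ and $u',u''$ are distinct elements of $U$.

List $U$ in order of decreasing probability of being the value of $u$. The $i$th element has probability at most $1/i$. By symmetry and the convergence of $\sum_j2^{-j/4}$, there is a power of two $D\in[2,10N]$ for which the following event $\mathcal E$ has probability $\rho\gg D^{-1/4}$:

> $a,p\in G$, the position of $u'$ in the list lies in $(D/2,D]$, and $u''$ occurs earlier in the list.

On $\mathcal E$, both ratios lie in the set $U_D$ of elements in positions at most $D$. Each value that $u'$ takes on $\mathcal E$ has probability at most $2/D$.

**Step 2: structured pieces.** Put $\varepsilon=(\rho/16D)^4$. Repeated use of the Balog–Szemerédi–Gowers theorem gives a partition $G=S_0\cup S_1\cup\dots\cup S_I$ with $\mathsf E(S_0)\le\varepsilon m^3$ and
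$$|S_i|\ge D^{-O(1)}m,\qquad|S_i-S_i|\le D^{O(1)}|S_i|\qquad(i\ge1).$$
In particular $I\le D^{O(1)}$.

For $y\in U_D$ put $w(y)=y/(y-1)$, so that $a+y(p-a)=(1-y)(a-w(y)p)$. Let $T_y(X,Y)$ count the pairs $(a,p)\in X\times Y$ for which this point lies in $B$. Two applications of Cauchy–Schwarz give
$$T_y(X,Y)\le m^{1/2}\big(\mathsf E(X)\mathsf E(Y)\big)^{1/4}.$$

For each $y\in U_D$, discard the pairs counted by $T_y(S_0,G)$ or $T_y(G,S_0)$. Also discard the pairs counted by any $T_y(S_i,S_j)$, with $i,j\ge1$, that is smaller than $\rho m^2/(8DI^2)$. At most $\rho m^2/4$ pairs are discarded in all. Let $\mathcal E'$ be the event that $\mathcal E$ occurs and $(a,p)$ is not discarded. Then $\Pr(\mathcal E')\ge\rho/2$.

Suppose that $\mathcal E'$ occurs, with $a\in S_i$ and $p\in S_j$, and let $y\in\{u',u''\}$. Then $i,j\ge1$ and $T_y(S_i,S_j)\ge D^{-O(1)}m^2$. By pigeonholing the point of $B$, some translate of $w(y)S_j$ meets $S_i$ in at least $D^{-O(1)}m$ points. Ruzsa's triangle inequality, with this intersection as the middle set, gives
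$$\mathrm d(S_i,w(y)S_j)\ll\log D. \tag{12}$$

**Step 3: many dilations of one piece.** Let $g(a,p)=\Pr(\mathcal E'\mid a,p)$, and set $g(a,a)=0$. By Cauchy–Schwarz,
$$m^{-3}\sum_{a_0,a,p\in B}g(a_0,p)g(a,p)\gg\rho^2.$$
So there is a point $a_0$ for which the event $\mathcal E''=\mathcal E'\cap\{g(a_0,p)>0\}$ has probability $\gg D^{-1/2}$. Let $S$ be the piece containing $a_0$.

Suppose that $\mathcal E''$ occurs and $p\in S_j$. Put $w'=w(u')$, $w''=w(u'')$ and $\xi=w'/w''$. By (12), $\mathrm d(S_j,\xi S_j)\ll\log D$. Applying (12) to $(a_0,p)$ gives $\mathrm d(S,w_0S_j)\ll\log D$ for some $w_0\ne0$. Hence
$$\mathrm d(S,\xi S)\le2\,\mathrm d(S,w_0S_j)+\mathrm d(S_j,\xi S_j)\ll\log D. \tag{13}$$

The ratio $\xi$ determines $u'$. Indeed, $|u'|=|u''|=1$ implies $\operatorname{Re}w'=\operatorname{Re}w''=1/2$. Since $w'\ne w''$, the ratio $\xi$ is not real. The equations $\operatorname{Re}w''=\operatorname{Re}(\xi w'')=1/2$ then determine $w''$, and hence $w'$.

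So each value that $\xi$ takes on $\mathcal E''$ has probability at most $2/D$, and there are $\gg D^{1/2}$ such values. Let $\mathcal R$ consist of these values together with $\pm1$. Then $\log|\mathcal R|\gg\log D$.

**Step 4: amplification.** Put $\|\xi\|=\log(|S-\xi S|/|S|)$ for $\xi\in\mathbb K$. The two inequalities of Ruzsa give
$$\|\xi\xi'\|\le\|\xi\|+\|\xi'\|,\qquad\|\xi+\xi'\|\le\|\xi\|+\|\xi'\|+\|{-1}\|,\qquad\|{-1}\|\le2\|1\|\ll\log D.$$
Also $\|\xi^{-1}\|=\|\xi\|$ for $\xi\ne0$. By (13), $\|\xi\|\ll\log D$ for every $\xi\in\mathcal R$.

Let $\delta_-$ and $\delta_+$ be nonzero elements of $\mathcal R-\mathcal R$ of least and greatest complex modulus. Put $t=\delta_-/(3\delta_+)$, so that $\|t\|\ll\log D$. Let $j$ be the least integer with $|\mathcal R|^j>5N$, and define
$$\Xi=\{\xi_0+\xi_1t+\dots+\xi_{j-1}t^{j-1}:\ \xi_i\in\mathcal R\}.$$
These $|\mathcal R|^j$ sums are distinct, since $|\delta_+|\sum_{i\ge1}|t|^i\le|\delta_-|/2$. By Horner's rule, each $\xi\in\Xi$ satisfies
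$$\|\xi\|\ll j\log D\le\Big(1+\frac{\log5N}{\log|\mathcal R|}\Big)\log D\ll\log N.\qquad∎$$

## 7. Proof of Proposition 3

Take $\delta=\beta$ in Proposition 7, so that $\theta$ and $N_0$ are absolute constants. Let $\kappa>0$ be a sufficiently small absolute constant, and put $N=\lfloor m^\kappa\rfloor$. We choose $\eta$ after $\kappa$, small enough that $N\ge N_0$ and that the estimates below hold. We claim that
$$\mathsf{Gain}>\theta H\log N. \tag{14}$$
Since $H>0$ and $\log N\gg1+\log m$, (14) and Lemma 5 imply Proposition 3.

Suppose that (14) fails. Let $G_3,G_4,\Phi_3,\Phi_4$ be given by Proposition 7, and put $G=G_3\cap G_4$. Each of $a,p,q$ lies outside $G$ with probability at most $2\beta$. By Lemma 6, with probability at least $10\beta-6\beta-\eta\ge3\beta$,
$$a,p,q\in G,\qquad u\ne1,\qquad\Phi_3(a,p,q)=0. \tag{15}$$

**Many triangles have few apex angles.** Factor the nonzero polynomial
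$$\Phi_3(x,y,x+T(y-x))=Q_0(T)\,Q_1(x,y,T)$$
so that $Q_1$ has no nonconstant factor in $\mathbb C[T]$. The degrees in $T$ and in $(x,y)$ are at most $5N$. We will show that
$$\Pr\big(Q_1(a,p,u)=0\big)\le\beta. \tag{16}$$

Let $e=\deg_TQ_1$, and suppose first that $e\ge1$. Let $\overline{Q_1}$ be obtained from $Q_1$ by conjugating its coefficients. The polynomials
$$Q_1(x,y,T)\qquad\text{and}\qquad T^e\,\overline{Q_1}(x^*,y^*,1/T),$$
in five independent variables, are coprime, because a common factor could involve only $T$. Their resultant in $T$ is therefore a nonzero polynomial in $x,y,x^*,y^*$, of degree at most $50N^2$. Since $\bar u=1/u$, it vanishes at $(a,p,\bar a,\bar p)$ whenever $Q_1(a,p,u)=0$. If $e=0$, use $Q_1$ itself in place of the resultant.

Taking a real or imaginary part, we obtain a nonzero real polynomial of degree at most $50N^2$, in the four real coordinates of $(a,p)$, that vanishes on the event in (16). Regard it as a polynomial in the coordinates of $p$. Apply (11) to one of its nonzero coefficients, to bound the number of $a$ for which it vanishes identically. For each other $a$, apply (11) to bound the number of zeros $p$. The probability in (16) is therefore
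$$O\big((100N^2)^{C_1}/m+\eta\big).$$
This is at most $\beta$ when $\kappa$ and $\eta$ are small, which proves (16).

Let $U$ be the set of roots of $Q_0$ in $\mathbb K\setminus\{1\}$ of modulus $1$. By (15) and (16), Lemma 10 applies. Let $S\subset G$ and $\Xi$ be the sets it provides.

**The elements of $\Xi$ have small height.** Let $\xi\in\Xi$ and $M=\lfloor\kappa^{-1/2}\rfloor$. For small $\kappa$, Ruzsa's triangle inequality gives
$$|S-\xi^MS|\le N^{O(M)}|S|<|S|^2.$$
So the map $(x,y)\mapsto x-\xi^My$ is not injective on $S^2$, and $\xi^M$ is a ratio of differences of points of $B$. By Lemma 4, $Mh(\xi)\ll H$. For small $\kappa$, (6) now yields
$$h(\xi)\le H/6\le h_4-\beta H. \tag{17}$$

**The contradiction.** By Cauchy–Schwarz, the number of points of $S^4$ on the hyperplane
$$\Pi_\xi:\quad x_4-x_3=\xi(x_2-x_1)$$
is at least
$$\frac{|S|^4}{|S-\xi S|}\ge N^{-O(1)}m^3>(5N+1)m^2 .$$
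At most $m^2$ of these points have $x_1=x_2$. By (17) and Proposition 7, $\Phi_4$ vanishes at all the others.

The restriction of $\Phi_4$ to $\Pi_\xi$ is thus a polynomial in $x_1,x_2,x_3$ of degree at most $5N$ with more than $5Nm^2$ zeros in $B^3$. By the Schwartz–Zippel lemma it vanishes identically. So $\Phi_4$ vanishes on $|\Xi|>5N$ distinct hyperplanes, although it is a nonzero polynomial of degree at most $5N$.

This contradiction proves (14), and with it Proposition 3 and Theorem 1. ∎
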